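\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm e}
\newcommand{\E}{\mathbf E}
\renewcommand{\Pr}{\mathbf P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\DF}{\mathcal E}

\title{Rapid Mixing for Sampling Solutions of Random $k$-SAT up to the Order of the Local Lemma Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the single-site Glauber dynamics on the satisfying assignments of a random $k$-CNF formula with $n$ variables and $\lfloor\alpha n\rfloor$ clauses.
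There is an absolute constant $c>0$ such that, for all large $k$ and all $\alpha\le c\,2^k/k^2$, with high probability the dynamics mixes in $O(n^6)$ steps from every initial solution.
This density is within a factor $O(k\ln k)$ of the density at which the solution space is known to shatter.
We know of no earlier polynomial bound for this chain at any density exponential in $k$.

The argument has three parts. We first adapt the method of Li and Yang (2026) for random graph colorings, and prove logarithmic coupling independence for a buffer around the high-degree variables.
We then show that, with the buffer pinned, the dynamics escapes from every solution, including those with large regions in which no variable can be flipped.
A comparison of Dirichlet forms joins the two estimates.
\end{abstract}

\maketitle

\section{Introduction}

Random $k$-SAT is the standard test case for algorithms on random constraint satisfaction problems.
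Let $\Phi(k,n,m)$ be the formula on a set $V$ of $n$ Boolean variables with $m=\lfloor\alpha n\rfloor$ independent clauses.
Each clause consists of $k$ distinct uniformly random variables with independent uniform signs.
Write $\Omega$ for the set of solutions and $\mu$ for the uniform distribution on $\Omega$.
The simplest way to sample from $\mu$ is the \emph{single-site Glauber dynamics}.
It picks a uniformly random variable, proposes a uniformly random value for it, and accepts unless a clause would be violated.

Three densities set the scale for large $k$.
The satisfiability threshold is $2^k\ln2-O(1)$ \cite{DSS22}.
A solution can be found efficiently up to $(1-o_k(1))2^k\ln k/k$ \cite{CO10}.
Just above that density, $\Omega$ shatters into exponentially many well-separated clusters \cite{AC08}, so the Glauber dynamics is not even irreducible.
Finally, $\alpha\asymp 2^k/k^2$ is the order up to which the Lov\'asz local lemma applies to formulas whose variables have the typical degree $k\alpha$.

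Sampling algorithms have moved steadily towards these densities.
Montanari and Shah \cite{MS07} approximated the free energy of a soft version of the model in the Gibbs uniqueness regime $\alpha\lesssim 2\ln k/k$.
Galanis, Goldberg, Guo, and Yang \cite{GGGY21} gave the first counting algorithm at a density exponential in $k$.
Faster samplers followed, by block dynamics on a marked set of variables \cite{CGG24} and by recursion \cite{HWY23}.
Chen, Lonkar, Wang, Yang, and Yin \cite{CLWYY25} reached $\alpha=2^k/\mathrm{poly}(k)$ by linear programming, in time $(n/\varepsilon)^{\mathrm{poly}(k,\alpha)}$.
See \cite{HLY26} for a recent fast sampler, and \cite{LWYZZ26} for worst-case formulas of bounded degree.

The single-site chain is harder to analyze, because a degree bound does not make it irreducible.
In the formula with clauses $x_i\vee\neg x_{i+1}\vee\dots\vee\neg x_{i+k-1}$ (indices modulo $n$), every variable has degree $k$, yet no variable of the all-true solution can be flipped.
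Markov chain samplers therefore run on a projection of $\Omega$ \cite{FGYZ21,CGG24}.
For monotone formulas the obstruction disappears, and Hermon, Sly, and Zhang \cite{HSZ19} proved rapid mixing.
For random formulas, \cite{CGG24} showed that most solutions are joined by moves of $O(\log n)$ variables, and connectivity under single flips is the subject of recent work of Wang, Yin, Yu, and Zhang \cite{WYYZ26}.
Connectivity alone does not bound the mixing time, which leaves the following question.
\begin{center}
\emph{Does the single-site Glauber dynamics for random $k$-SAT mix in polynomial time,\\ from every initial solution, at densities $2^k/\mathrm{poly}(k)$?}
\end{center}

We show that it does, up to a constant multiple of the local lemma threshold.

\begin{theorem}\label{thm:main}
Let $c=10^{-11}$. For every sufficiently large $k$ and every $\alpha\le c\,2^k/k^2$, with probability $1-o_n(1)$ the formula $\Phi(k,n,\lfloor\alpha n\rfloor)$ is satisfiable and its single-site Glauber dynamics satisfies
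\[
 \tau_{\mathrm{mix}}(\varepsilon)\le n^5\bigl(n+\ln(1/\varepsilon)\bigr)\qquad\text{for every }\varepsilon\in(0,1).
\]
On the same event, the conclusion holds for every formula obtained by deleting clauses.
\end{theorem}

The exponent does not depend on $k$ or $\alpha$, and the density is exponentially larger than the Gibbs uniqueness threshold.
We have not optimized $c$ or the exponent.

\subsection{Proof overview}
Our starting point is the analysis of colorings of $\mathcal G(n,d/n)$ by Li and Yang \cite{LY26}.
They surround the high-degree vertices with a buffer.
They then bound coupling independence \cite{CZ23} by $O(\ln n)$, using contraction at good places and adding up the costs of bad places.
This gives a polynomial bound for a marginal distribution, which they compare back to the original chain.
We follow this plan, with one change.
Their coupling works under every pinning, which is too much to ask of $k$-SAT: a pinning can turn a cycle of clauses into a cycle of implications, and this disconnects the solutions.
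We therefore pin only variables of the buffer, and treat the remaining variables by a separate argument.

\subsubsection*{First step: coupling independence for the buffer}
We enlarge the set of high-degree variables to a set $B$ such that every clause not contained in $B$ has at most two variables in $B$.
Closures of this kind appear in \cite{CF14,GGGY21}.
The connected pieces of $B$ are called \emph{blocks} (Definition~\ref{def:buffer}).
Let $\mathcal W_1$ denote the Wasserstein distance for the Hamming metric.

\begin{theorem}[Coupling independence]\label{thm:CI}
Under the hypotheses of Theorem~\ref{thm:main}, with probability $1-o_n(1)$, any two feasible pinnings $\sigma,\sigma'$ of a union of blocks that differ on only one block satisfy
\[
 \mathcal W_1\bigl(\mu(\cdot\mid\sigma),\mu(\cdot\mid\sigma')\bigr)\le k\ln n .
\]
\end{theorem}

The coupling exchanges a cluster between two independent solutions, as in disagreement percolation \cite{vdB93}.
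A clause outside $B$ joins the cluster with probability $O(2^{-k})$, whereas a block is absorbed whole.
The same estimate yields a Poincar\'e inequality for the marginal distribution on $B$.

\subsubsection*{Second step: mixing with the buffer pinned}
With $B$ pinned, all degrees are bounded, but the example above shows that this is not enough.
We need a burn-in argument in the spirit of \cite{DF03}, and we give one in three stages.
After $O(\ln k)$ sweeps, the law of the chain has density at most $2^{n/(2k)}$ with respect to the uniform distribution on the cube, apart from a set of small mass.
This controls partial assignments of linear size.
A differential inequality of Kirkwood--Salsburg type \cite{Rue69} then carries the bound down to partial assignments of every size.
From such a law, two copies coalesce in $O(\ln n)$ sweeps.
This last stage uses a bounding chain \cite{Hub04} and a space-time percolation argument related to \cite{HSZ19}.

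\subsubsection*{Final step: Markov chain comparison}
We split the variance according to the values on $B$, as in \cite{JSTV04}.
The second step bounds the conditional variance and the first step bounds the variance of the conditional mean.
The local lemma shows that flipping one variable of $B$ preserves a polynomial fraction of the extensions, which links the two bounds.

\subsection{Discussion}

\subsubsection*{Sampling}
An initial solution can be found in expected polynomial time.
Satisfy the clauses inside $B$ as in Lemma~\ref{lem:connected}, and apply the Moser--Tardos algorithm \cite{MT10} to the rest.
Theorem~\ref{thm:main} then gives an almost uniform sampler whose running time is polynomial in $n$ and $\ln(1/\varepsilon)$.

\subsubsection*{Larger densities}
We do not reach the shattering density: a factor of order $k\ln k$ remains.
Our estimates add influences without using cancellation between signs.
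They require $k^2\alpha2^{-k}$ to be small, so closing the gap will need a further idea.

\subsection{Organization of this paper}
Section~\ref{sec:notation} fixes the parameters and states the two standard results we use.
Section~\ref{sec:random} collects the properties of the random formula, after which no further randomness of the formula is used.
Section~\ref{sec:CI} proves Theorem~\ref{thm:CI} and treats the marginal on the buffer.
Section~\ref{sec:pinned} treats the pinned formula, and Section~\ref{sec:mixing} proves Theorem~\ref{thm:main}.

\subsection*{AI disclosure}
This paper and its proofs were produced by an AI model and have not been refereed.

\section{Notations}\label{sec:notation}

Throughout, $k$ is a sufficiently large fixed integer, $n$ is sufficiently large in terms of $k$, and $\alpha\le c2^k/k^2$. We set
\[
 c=10^{-11},\qquad D=\frac{8c\,2^k}{k},\qquad \delta=4^{-k},\qquad z=1+\frac{10}{k},\qquad \eta=\frac1{100}.
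\]
Thus $k\alpha\le D/8$, $kD2^{-k}=8c$ and $z^k\le\e^{10}$.
We fix an order on $V$.
The variables of a clause $C$, or of a set $S$ of clauses, are denoted by $\vbl(C)$ or $\vbl(S)$.
The degree of a variable is the number of clauses containing it, and a variable is \emph{high} if its degree exceeds $D$.
A family of sets is \emph{connected} if its intersection graph is connected, and we identify a clause with its set of variables for this purpose.

For a partial assignment $A$, we write $|A|=|\dom A|$, and $p(A)$ for the mass that a measure $p$ gives to the extensions of $A$.
A measure $p$ of total mass at most one on a Boolean cube is \emph{spread} if
\[
 p(A)\le (z/2)^{|A|}\qquad\text{for every partial assignment }A .
\]

\subsubsection*{Markov chains}
A variable is \emph{blocked} in a solution if its literal is the only true literal of some clause.
The heat-bath operator $P_v$ leaves a blocked variable $v$ unchanged and gives an unblocked one a uniform value.
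The Glauber dynamics is $\frac1n\sum_vP_v$.
For the uniform distribution $\mu$ on a set $\Omega$ of solutions, put
\begin{equation}\label{eq:DF}
 \DF_\mu(f)=\sum_v\|f-P_vf\|_{L^2(\mu)}^2=\frac1{2|\Omega|}\sum_{\{\sigma,\tau\}}(f(\sigma)-f(\tau))^2 ,
\end{equation}
where the last sum is over unordered pairs of solutions that differ in one variable.

\begin{lemma}[\cite{LP17}]\label{lem:gap}
A reversible, positive semidefinite chain with spectral gap at least $g>0$ and smallest stationary probability $\mu_{\min}$ has $\tau_{\mathrm{mix}}(\varepsilon)\le\lceil g^{-1}\ln(1/(\varepsilon\mu_{\min}))\rceil$.
\end{lemma}

\subsubsection*{The local lemma}
\begin{lemma}[\cite{EL75,HSS11}]\label{lem:LLL}
Let $x\in(0,1)$. Consider a CNF formula under a uniformly random assignment.
Suppose each clause meets at most $d$ others and is violated with probability at most $x(1-x)^d$.
Then the formula is satisfiable, and each clause is violated with probability at most $x$ conditional on any set of other clauses being satisfied.
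If an event is determined by variables that together meet at most $j$ clauses, then conditioning on all clauses being satisfied increases its probability by a factor of at most $(1-x)^{-j}$.
\end{lemma}

\section{Random Formula Properties}\label{sec:random}

We establish five properties, (P1)--(P5).
Each holds with probability $1-o_n(1)$, and each is preserved when clauses are deleted.
If $H$ is a fixed set of $\rho n$ variables and $j=|\vbl(C)\cap H|$ for a random clause $C$, we will use
\begin{equation}\label{eq:moments}
 \E\binom jr\le\binom kr\rho^r\qquad(r\ge0).
\end{equation}

\subsection{Expansion of small sets of clauses}

\begin{lemma}\label{lem:expansion}
With probability $1-o_n(1)$,
\begin{itemize}
\item[(P1)] every set $S$ of at most $\delta n$ clauses has $|\vbl(S)|\ge(k-2)|S|$.
\end{itemize}
\end{lemma}
\begin{proof}
Reveal the $kt$ variables of $t$ given clauses one at a time.
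Each repeats an earlier one with conditional probability at most $2kt/n$.
A violation of (P1) needs at least $2t$ repetitions.
The expected number of violating sets of size $t$ is therefore at most
\[
 \binom mt\binom{kt}{2t}\Bigl(\frac{2kt}n\Bigr)^{2t}\le\Bigl(\frac{\e^3\alpha k^4t}{n}\Bigr)^t .
\]
The base is at most $1/2$ for $t\le\delta n$ and tends to zero for fixed $t$, so the sum over $t$ is $o_n(1)$.
\end{proof}

For a set $S$ of at most $\delta n$ clauses, (P1) has two consequences.
\begin{itemize}
\item[(E1)] At least $2|\vbl(S)|-k|S|\ge(k-4)|S|$ variables occur in exactly one clause of $S$.
\item[(E2)] By Hall's theorem, each clause of $S$ can be assigned $k-2$ of its variables, which it \emph{owns}, so that no variable has two owners.
\end{itemize}

\subsection{Small total degree of high variables}

\begin{lemma}\label{lem:degrees}
Let $h=\lceil\delta^2n\rceil$. With probability $1-o_n(1)$,
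\begin{itemize}
\item[(P2)] there are fewer than $h$ high variables, and their total degree is less than $Dh$;
\item[(P3)] for every connected set $T$ of $t$ clauses with $1\le t\le n/(7k^2)$, the high variables in $\vbl(T)$ have total degree at most $8(kt+\ln n)$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a set $H$ of at most $n/(7k)$ variables.
By \eqref{eq:moments},
\[
 \E\,\e^{|\vbl(C)\cap H|}\le\bigl(1+(\e-1)|H|/n\bigr)^k\le1+2k|H|/n .
\]
So the number $Z$ of incidences between $H$ and any given set of at most $m$ random clauses satisfies
\begin{equation}\label{eq:mgf}
 \E\,\e^Z\le\e^{2k\alpha|H|}\le\e^{D|H|/4}.
\end{equation}
The probability that some $h$ variables have total degree at least $Dh$ is thus at most $(\e16^k)^h\e^{-3Dh/4}=o_n(1)$. This gives (P2).

A connected set of $t$ clauses has a spanning tree.
There are at most $4^t$ rooted plane trees and $m^t$ ways to label one by clauses, and a random clause meets a given clause with probability at most $k^2/n$.
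Hence the expected number of connected sets of $t$ clauses is at most $m4^t2^{kt}$.

Condition on the clauses of one such set $T$, and put $w=8(kt+\ln n)$.
If (P3) fails for $T$, then one of the at most $2^{kt}$ sets $H\subseteq\vbl(T)$ has total degree at least $\max\{D|H|,w\}$.
The clauses of $T$ contribute at most $kt$ to this total.
By \eqref{eq:mgf}, this has probability at most $\e^{kt-3w/4}$ for each $H$.
The failure probability is at most $\sum_{t\ge1}m\,4^t4^{kt}\e^{-5kt}n^{-6}=o_n(1)$.
\end{proof}

\subsection{Few critical clauses}

A clause $C$ is \emph{critical} under a partial assignment $A$ if exactly one of its literals on $\dom A$ is true.
Write $j(C)=|\vbl(C)\cap\dom A|$ and
\[
 a_j=\min\{1,(z/2)^{k-2-j}\}\le4\e^{10}2^{j-k}.
\]

\begin{lemma}\label{lem:critical}
With probability $1-o_n(1)$,
\begin{itemize}
\item[(P4)] every partial assignment $A$ with $|A|\le n/16$ satisfies $\sum_Ca_{j(C)}\le13|A|/k$, where the sum is over the clauses that are critical under $A$ and have $j(C)\ge2$.
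\end{itemize}
\end{lemma}
\begin{proof}
Fix $A$ with $|A|=s=\rho n\ge1$, and put $\lambda=\frac k4\ln(1/\rho)$.
Let $Y$ be the contribution of one random clause.
Given $j=j(C)$, the clause is critical with probability $j2^{-j}$.
Since $\e^y-1\le y\e^y$,
\[
 \E\,\e^{\lambda Y}-1\le4\e^{10}2^{-k}\lambda\;\E\bigl[j\,\rho^{-ka_j/4};\,j\ge2\bigr].
\]
For $j\le0.9k$ we have $ka_j/4\le\theta:=1/\log_2k$.
By \eqref{eq:moments}, $\E[j;j\ge2]\le k\rho\min\{1,k\rho\}$.
Also $\rho^{-\theta}\min\{1,k\rho\}\le k^\theta=2$.
So these values of $j$ contribute at most $2k\rho$ to the last expectation.
The values $j>0.9k$ have probability at most $2^k\rho^{0.9k}$.
They contribute at most $k2^k\rho^{0.65k}\le k\rho$, because $\rho\le1/16$.
Therefore
\[
 m\bigl(\E\,\e^{\lambda Y}-1\bigr)\le12\e^{10}c\,\lambda s/k\le\lambda s/k .
\]
By Markov's inequality, (P4) fails for $A$ with probability at most $\e^{-12\lambda s/k}=\rho^{3s}$.
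There are at most $(2\e/\rho)^s\le\rho^{-2s}$ choices of $A$, and $\sum_{1\le s\le n/16}(s/n)^s=o_n(1)$.
\end{proof}

For $\sigma,\tau\in\{0,1\}^V$, the \emph{hybrid at $v$} takes the values of $\tau$ before $v$ and those of $\sigma$ after $v$.
Let $N(\sigma,\tau)$ count the clauses $C$ with the following property: for some $v\in\vbl(C)$, all other literals of $C$ are false in the hybrid at $v$.

\begin{lemma}\label{lem:hybrid}
With probability $1-o_n(1)$,
\begin{itemize}
\item[(P5)] $\sum_{\sigma,\tau\in\{0,1\}^V}64^{N(\sigma,\tau)}\le4^n\,2^{n/(100k)}$.
\end{itemize}
\end{lemma}
\begin{proof}
For fixed $\sigma,\tau$, each clause is counted independently with probability at most $k2^{1-k}$.
Hence $\E\,64^{N(\sigma,\tau)}\le\e^{126cn/k}$, and Markov's inequality applies.
\end{proof}

From now on the formula is any fixed formula with at most $m$ clauses that satisfies (P1)--(P5).

\subsection{High-degree buffers}

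\begin{definition}\label{def:buffer}
Start with the set of high variables.
While some clause has at least three, but not all, of its variables in the set, add all its variables.
The final set is the \emph{buffer} $B$, and $U=V\setminus B$.
A clause is \emph{bad} if it is contained in $B$, and \emph{good} otherwise.
The \emph{blocks} are the vertex sets of the components of the hypergraph of bad clauses on $B$.
For $F\subseteq B$, put
\[
 \wt(F)=\sum_{v\in F}\Bigl(1+\frac{\deg v}{D}\Bigr).
\]
\end{definition}

A good clause has at least $k-2$ variables in $U$, and every variable of $U$ has degree at most $D$.
The next lemma adds up the costs of the blocks met by a connected structure.

\begin{lemma}\label{lem:weight}
There are fewer than $h$ bad clauses, and $|B|\le\wt(B)\le3k\delta^2n$.
Let $S$ be a set of $t\le\delta n$ good clauses and $F$ a nonempty union of blocks.
If the clauses of $S$ and the blocks of $F$ form a connected family, then
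\[
 \wt(F)\le\eta\,(t+\ln n).
\]
\end{lemma}
\begin{proof}
Let $F$ be any union of blocks. Suppose it contains $h_F$ high variables, of total degree $W_F\ge Dh_F$.
Order the bad clauses in $F$ as they were used in Definition~\ref{def:buffer}, with the unused ones last.
Each has at least three variables that are high or occur in an earlier clause.
So the first $i$ of them cover at most $h_F+(k-3)i$ variables.
For $i=h_F+1\le h$ this would contradict (P1).
Hence $F$ contains at most $h_F$ bad clauses, and at most $(k-3)h_F$ variables that are not high.
It follows that
\begin{equation}\label{eq:wt}
 \wt(F)\le2(k-3)h_F+2W_F/D\le2kW_F/D .
\end{equation}
Taking $F=B$ and using (P2) proves the first sentence.

Now let $T$ consist of $S$ and the bad clauses in $F$.
If $T$ is empty, then $F$ is a single high variable, and we take for $T$ one clause containing it.
In either case $T$ is connected, covers $F$, and has at most $t+1+h_F\le n/(7k^2)$ clauses.
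By (P3),
\[
 W_F\le8\bigl(k(t+1+W_F/D)+\ln n\bigr).
\]
As $8k/D\le1/2$, we get $W_F\le16(k(t+1)+\ln n)$.
Then \eqref{eq:wt} gives $\wt(F)\le64k^2(t+\ln n)/D$, which proves the claim for large $k$.
\end{proof}

An assignment of a union of blocks is \emph{valid} if it satisfies the bad clauses inside that union.

\begin{lemma}\label{lem:connected}
Every union of blocks has a valid assignment, and its valid assignments are connected under single flips.
\end{lemma}
\begin{proof}
We prove this for every set of bad clauses, by induction on its size.
The empty set is trivial.
Otherwise, by (E1), some clause $C$ has a variable $v$ that occurs in no other clause of the set.
In any solution we may set $v$ so that it satisfies $C$.
Keeping this value of $v$, apply the induction hypothesis to the remaining clauses and variables.
\end{proof}

\section{Coupling Independence for the Buffer}\label{sec:CI}

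\subsection{Extensions of a buffer assignment}
For a valid $\xi\in\{0,1\}^B$, a \emph{reduced clause} is the restriction to $U$ of a good clause that $\xi$ does not satisfy.
Let $\Omega_\xi\subseteq\{0,1\}^U$ be the set of solutions of the reduced clauses, and $\mu_\xi$ the uniform distribution on it.
Let $\nu(\xi)=|\Omega_\xi|/|\Omega|$ be the marginal of $\mu$ on $B$.

\begin{lemma}\label{lem:extension}
For every valid $\xi$, the set $\Omega_\xi$ is nonempty and $\mu_\xi$ is spread.
If valid assignments $\xi,\xi'$ agree outside $F\subseteq B$, then
\[
 |\Omega_\xi\cap\Omega_{\xi'}|\ge\e^{-\wt(F)}|\Omega_\xi| .
\]
In particular, $\nu(\xi')\ge\e^{-\wt(F)}\nu(\xi)$.
\end{lemma}
\begin{proof}
Put $x=1/(kD)$.
The restriction to $U$ of a good clause meets at most $kD-1$ others, and is violated with probability at most $2^{2-k}\le x/\e$.
So Lemma~\ref{lem:LLL} applies to any family of such restrictions.
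It gives $\Omega_\xi\ne\emptyset$ and $\mu_\xi(A)\le2^{-|A|}(1-x)^{-D|A|}\le(z/2)^{|A|}$.

Let $\Psi_0$ consist of the reduced clauses that come from good clauses not meeting $F$. This family is the same for $\xi$ and $\xi'$.
Let $\Psi_1$ consist of the restrictions to $U$ of all good clauses meeting $F$, so $|\Psi_1|\le D\wt(F)$.
Every element of $\Omega_\xi$ satisfies $\Psi_0$, and every solution of $\Psi_0\cup\Psi_1$ lies in $\Omega_\xi\cap\Omega_{\xi'}$.
By Lemma~\ref{lem:LLL}, a fraction at least $(1-x)^{|\Psi_1|}\ge\e^{-\wt(F)}$ of the solutions of $\Psi_0$ also satisfy $\Psi_1$.
\end{proof}

Together with Lemma~\ref{lem:connected}, this shows that the formula is satisfiable.

\subsection{Exchanging a cluster}
Fix a union $\Lambda$ of blocks, a valid assignment $\tau$ of $\Lambda$, and a block $b$ outside $\Lambda$.
Variables and blocks outside $\Lambda$ are called \emph{free}.
Let $X,X'$ be independent samples from $\mu(\cdot\mid\tau)$.
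Start with $K=b$, and repeat the following step, in a fixed order, for as long as possible.
\begin{quote}
Choose a good clause $C$ that meets $K$, has a free variable outside $K$, and whose literals on $U\setminus K$ are all false in $X$ or all false in $X'$.
Add to $K$ the variables of $C$ in $U$ and the free blocks that meet $C$.
We say that $C$ is \emph{used}.
\end{quote}
The condition on the literals only becomes easier as $K$ grows, so the final set $K$ does not depend on the order.
Let $(Y,Y')$ be obtained from $(X,X')$ by exchanging the values on $K$.

\begin{lemma}\label{lem:swap}
The pair $(Y,Y')$ has the same law as $(X,X')$.
\end{lemma}
\begin{proof}
If the free variables of a clause lie entirely inside $K$ or entirely outside $K$, then $Y$ and $Y'$ satisfy it.
This covers all bad clauses.
Any other clause is good and cannot be used at the end of the process.
It therefore has a true literal on $U\setminus K$ in $X$, and one in $X'$.
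So $Y$ and $Y'$ are solutions extending $\tau$.

Each used clause has all its variables of $U$ in $K$.
The same sequence of steps is therefore legal for $(Y,Y')$, with the two copies exchanged.
No further step is possible, since that depends only on the values outside $K$.
Thus $(Y,Y')$ produces the same set $K$.
The exchange is an involution on pairs of solutions extending $\tau$, so it preserves the uniform distribution.
\end{proof}

\subsection{Logarithmic bound for coupling independence}
For a set $S$ of good clauses, let $F(S)$ be the union of $b$ and the free blocks that meet $S$.
Let $\mathcal S_t$ be the family of sets $S$ of $t$ good clauses whose sets of free variables, together with the blocks of $F(S)$, form a connected family.
The first $t$ used clauses always form a member of $\mathcal S_t$.
Put
\[
 t_0=\lfloor\delta n\rfloor,\qquad q_t=\bigl(2^7\e^{10}2^{-k}\bigr)^t .
\]

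\begin{lemma}\label{lem:cluster}
Let $t\le t_0$ and $S\in\mathcal S_t$.
Conditional on any values of $X$ and $X'$ on $B$, the probability that the first $t$ used clauses form $S$ is at most $q_t$.
Moreover, $|\mathcal S_t|\,q_t\le n^\eta\e^{-t}$.
\end{lemma}
\begin{proof}
By (E1), at least $(k-6)t$ variables of $U$ occur in exactly one clause of $S$.
Such a variable is outside $K$ when its clause is used, so its literal is false in the copy responsible for that step.
There are $2^t$ ways to choose the responsible copies.
Given the values on $B$, the restrictions of $X$ and $X'$ to $U$ are independent and spread.
The probability is thus at most $2^t(z/2)^{(k-6)t}\le q_t$.

To count $\mathcal S_t$, list the good clauses that meet $b$, and scan the list.
Whenever the scanned clause belongs to $S$, append all unlisted good clauses that meet its variables in $U$ or its free blocks.
By connectivity, all of $S$ is listed.
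By Lemma~\ref{lem:weight}, the length of the list is at most
\[
 kDt+D\wt(F(S))\le\ell_t:=D(2kt+\eta\ln n).
\]
The set $S$ is determined by the positions of its members in the list.
With $y=1/(kD)$, we obtain
\[
 |\mathcal S_t|\le y^{-t}(1+y)^{\ell_t}\le(\e^2kD)^tn^\eta .
\]
Hence $|\mathcal S_t|q_t\le n^\eta(2^{10}\e^{12}c)^t\le n^\eta\e^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CI}]
Let $b$ be the block on which the pinnings differ, and $\tau$ their common part.
Condition on $X_b=\sigma_b$ and $X'_b=\sigma'_b$.
By Lemma~\ref{lem:swap}, $(X,Y)$ is then a coupling of the two measures, and it agrees outside $K$.
Let $t$ be the number of used clauses.
Lemma~\ref{lem:cluster} gives $\Pr[t\ge j]\le n^\eta\e^{-j}$ for $j\le t_0$.
If $t<t_0$, then $|K|\le kt+\eta(t+\ln n)$ by Lemma~\ref{lem:weight}.
So $\E|K|\le(k+1)(\eta\ln n+3)+\eta\ln n+o_n(1)\le k\ln n$.
\end{proof}

\subsection{The marginal on the buffer}
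For a function $g$ on valid assignments of $B$, define
\[
 \mathcal D(g)=\sum_{\{\xi,\xi'\}}\min\{\nu(\xi),\nu(\xi')\}\,(g(\xi)-g(\xi'))^2,
\]
where the sum is over unordered pairs that differ in one variable.

\begin{proposition}\label{prop:marginal}
For every $g$, we have $\Var_\nu g\le n^{1.1}\mathcal D(g)$.
\end{proposition}
\begin{proof}
Let $F$ be a union of blocks, and fix a valid assignment outside $F$.
There are at most $4^{|F|}$ ordered pairs of valid completions.
By Lemma~\ref{lem:connected}, each pair is joined by a simple path of length at most $2^{|F|}$.
By Lemma~\ref{lem:extension}, $\nu$ varies by a factor of at most $\e^{\wt(F)}$ over the completions.
The Cauchy--Schwarz inequality along the paths gives
\begin{equation}\label{eq:paths}
 \sum_{\xi,\xi'\text{ equal outside }F}\nu(\xi)\,(g(\xi)-g(\xi'))^2\le8^{|F|}\e^{\wt(F)}\mathcal D(g)\le\e^{4\wt(F)}\mathcal D(g).
\end{equation}

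We now use the martingale decomposition of the variance, as in \cite{LY93}.
Order the blocks as $b_1,b_2,\dots$, and let $g_i$ be the conditional expectation of $g$ given the first $i$ blocks.
Then $\Var_\nu g=\sum_i\E(g_i-g_{i-1})^2$.
Fix $i$, draw the assignment $\tau$ of the first $i-1$ blocks from $\nu$, and run the exchange with $b=b_i$.
Given $\tau$, $X_b$ and $X'_b$, Lemma~\ref{lem:swap} shows that $g(X_B)$ and $g(Y_B)$ have means $g_i(\tau,X_b)$ and $g_i(\tau,X'_b)$.
By Jensen's inequality,
\begin{equation}\label{eq:martingale}
 \E(g_i-g_{i-1})^2=\tfrac12\E\bigl(g_i(\tau,X_b)-g_i(\tau,X'_b)\bigr)^2\le\tfrac12\E\bigl(g(X_B)-g(Y_B)\bigr)^2 .
\end{equation}
By Lemma~\ref{lem:cluster}, conditional on any $X_B,X'_B$, the probability that $K\cap B=F$ is at most
\[
 p(F):=n^\eta\e^{-t_0}+\sum_{t<t_0}\ \sum_{S\in\mathcal S_t:\,F(S)=F}q_t .
\]
This bound does not depend on the values of $\tau$.
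Since $X_B$ has law $\nu$, inequality \eqref{eq:paths} bounds the right side of \eqref{eq:martingale} by $\mathcal D(g)\sum_Fp(F)\e^{4\wt(F)}$.
Lemmas~\ref{lem:weight} and~\ref{lem:cluster} give
\[
 \sum_Fp(F)\e^{4\wt(F)}\le n^\eta\e^{-t_0+5\wt(B)}+\sum_{t\ge0}n^\eta\e^{-t}\e^{4\eta(t+\ln n)}\le n^{0.1}.
\]
Sum over the at most $n$ blocks.
\end{proof}

\section{Rapid Mixing with the Buffer Pinned}\label{sec:pinned}

Fix a valid $\xi\in\{0,1\}^B$.
In this section only variables of $U$ are updated, and all estimates are uniform in $\xi$.

\begin{proposition}\label{prop:pinned}
For every $f:\Omega_\xi\to\mathbb R$, we have $\Var_{\mu_\xi}f\le n^{1.1}\DF_{\mu_\xi}(f)$.
\end{proposition}

A \emph{sweep} updates the variables of $U$ once each, in order. Denote its kernel by $\Sigma$.
Let $\mathcal L=\sum_{v\in U}(P_v-I)$, and put
\[
 t_1=\lceil\log_2(2k)\rceil+1,\qquad t_2=kn,\qquad s_0=\lceil20\ln n\rceil .
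\]
We will show that the kernel $M=\Sigma^{t_1}\e^{t_2\mathcal L}\Sigma^{2s_0}$ forgets its initial state.
The next three subsections treat its three factors.

\subsection{Reaching a bounded density}

\begin{lemma}\label{lem:density}
From every initial solution, the law after $t_1$ sweeps dominates a measure $p_0$ of mass $1-o_n(1)$ with $\max_\sigma p_0(\sigma)\le2^{-|U|+n/(2k)}$.
\end{lemma}
\begin{proof}
If one sweep can lead from $\sigma$ to $\tau$, it does so with probability $2^{-|U|+\beta(\sigma,\tau)}$.
Here $\beta(\sigma,\tau)$ is the number of variables that are blocked when they are updated.
A clause that blocks $v$ keeps its true literal at $v$ for the rest of the sweep, so it blocks no later variable.
Therefore $\beta(\sigma,\tau)\le N(\sigma,\tau)$, where $\sigma$ and $\tau$ are extended by $\xi$.

Let $X_t$ be the state after $t$ sweeps, and $\beta_t=\beta(X_{t-1},X_t)$.
For $t\ge2$ and $r\ge n/(4k)$, conditioning on $X_{t-2}$ gives
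\begin{align*}
 \Pr[\beta_{t-1}\le r,\ \beta_t>r/2]
 &\le\sum_{\sigma,\tau:\,\beta(\sigma,\tau)>r/2}2^{-2|U|+r+\beta(\sigma,\tau)}\\
 &\le2^{-2|U|+r}\,32^{-r/2}\sum_{\sigma,\tau}64^{N(\sigma,\tau)}
 \le2^{2|B|+n/(100k)-3r/2}\le2^{-n/(4k)} .
\end{align*}
We used (P5) and $|B|\le n/(200k)$.
Start from $\beta_1\le n$, and apply this with $r=n/2^{t-2}$ for $t=2,\dots,t_1$.
With probability $1-o_n(1)$ we obtain $\beta_{t_1}\le n/(2k)$.
The measure $p_0(\sigma)=\Pr[X_{t_1}=\sigma,\ \beta_{t_1}\le n/(2k)]$ has the required properties.
\end{proof}

\subsection{From bounded density to a spread measure}

\begin{lemma}\label{lem:spread}
If $p_0$ is as in Lemma~\ref{lem:density}, then $p_0\e^{t_2\mathcal L}$ is spread.
\end{lemma}
\begin{proof}
Let $p_t=p_0\e^{t\mathcal L}$. For partial assignments $A$ on $U$, define
\[
 r_t(A)=\frac{p_t(A)}{(z/2)^{|A|}},\qquad r_t^*=\max_Ar_t(A).
\]
Clearly $r_t(\emptyset)\le1$.
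The kernel $\e^{t\mathcal L}$ is symmetric and stochastic, so $\max_\sigma p_t(\sigma)\le\max_\sigma p_0(\sigma)$.
For $|A|>n/16$, this gives $r_t(A)\le2^{n/(2k)}z^{-n/16}\le1$.

Suppose that $1\le|A|\le n/16$.
For $v\in\dom A$, let $A^v$ be $A$ with $v$ flipped, and $A-v$ be $A$ with $v$ unassigned.
An unblocked variable flips at rate $1/2$, and $p_t(A^v)=p_t(A-v)-p_t(A)$. Hence
\begin{align*}
 \frac{d}{dt}p_t(A)&=\frac12\sum_{v\in\dom A}\bigl[p_t(A^v,\ v\text{ unblocked})-p_t(A,\ v\text{ unblocked})\bigr]\\
 &\le\sum_{v\in\dom A}\Bigl[\tfrac12p_t(A-v)-p_t(A)+\tfrac12p_t(A,\ v\text{ blocked})\Bigr].
\end{align*}
Suppose a good clause $C$ blocks $v$ in an extension of $A$.
Then $C$ is critical under $A$, and $v$ is determined by $C$ and $A$.
Also, all literals of $C$ on $U\setminus\dom A$ are false, and there are at least $k-2-j(C)$ of them.
This event has mass at most $r_t^*(z/2)^{|A|}a_{j(C)}$.

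The critical clauses with $j(C)=1$ have total weight at most $D|A|a_1\le64\e^{10}c|A|/k\le|A|/k$.
By (P4), the others have total weight at most $13|A|/k$.
Dividing by $(z/2)^{|A|}$, we obtain
\[
 \frac d{dt}r_t(A)\le|A|\Bigl[\Bigl(\frac1z+\frac7k\Bigr)r_t^*-r_t(A)\Bigr]\le|A|\Bigl[\Bigl(1-\frac2k\Bigr)r_t^*-r_t(A)\Bigr].
\]
Whenever $r_t^*>1$, every maximizing $A$ has $1\le|A|\le n/16$.
The right derivative of $r_t^*$ is then at most $-2r_t^*/k$.
As $r_0^*\le2^n$, it follows that $r_t^*\le\max\{1,2^n\e^{-2t/k}\}$.
The right side equals one at $t=t_2$.
\end{proof}

\subsection{Coalescence from spread measures}
Run $2s_0$ sweeps from an initial solution.
A \emph{cell} is a pair $(v,t)$ with $v\in U$ and $0\le t\le2s_0$.
Cells are ordered in time, first by $t$ and then by $v$.
Each cell carries a \emph{bit}: the initial value of $v$ if $t=0$, and the uniformly random proposal for $v$ in sweep $t$ otherwise.
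The \emph{value} of a cell is the value of $v$ after sweep $t$.
It equals the bit if the proposal is accepted, and the opposite of the bit if it is rejected.

We mark cells in time order, leaving those of sweep $0$ unmarked.
A cell on a variable of a reduced clause $C$ is \emph{weak for $C$} if it is marked or its bit makes the literal of $C$ false.
The clause $C$ \emph{marks} a cell $(v,t)$ with $t\ge1$ and $v\in\vbl(C)$ if
\begin{itemize}
\item the bit of $(v,t)$ makes the literal of $C$ false, and
\item the most recent cells of all other variables of $C$ are weak for $C$.
\end{itemize}
By induction, the value of an unmarked cell equals its bit, and a clause that rejects a proposal marks the corresponding cell.

Let $C$ be a reduced clause of width $w\in[k-2,k]$, and list the cells of its variables in time order.
A \emph{run} of $C$ is a maximal interval of at least $w$ consecutive entries that are all weak for $C$.
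If a run has $w+\ell$ entries, its last $1+\ell$ entries are its \emph{heads}, and its \emph{size} is $1+\ell$.
Different runs of one clause are disjoint.
If $C$ marks a cell, then that cell is a head of a run of $C$, and this run contains the most recent cells of the other variables of $C$.

Two runs are \emph{adjacent} if a head of one is a cell of the other.
A \emph{cluster} is a connected component of runs, and its size is the sum of their sizes.
The sweep indices in a run differ by at most its size, so the same is true of a cluster.

\begin{lemma}\label{lem:runs}
If the initial solution is drawn from a spread measure, then the mass of the event that some cluster has size at least $s_0$ is $o_n(1)$.
\end{lemma}
\begin{proof}
\emph{Reduction to logarithmic size.}
Reveal the cells in time order, and form runs and clusters from the revealed cells only.
After sweep $0$ there is no run, because the initial state is a solution.
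A new cell creates or extends at most $D$ runs.
Each of these joins at most $k$ old clusters, since all runs with a common head lie in one cluster.
So if a cluster of size at least $s_0$ ever appears, the first one has size at most $2kDs_0$.
Such a cluster involves at most $\delta n$ clauses.

\emph{The probability of a given cluster.}
Fix a candidate for this cluster.
It is a connected family of intervals with sizes $1+\ell_1,\dots,1+\ell_r$, in which intervals of the same clause are disjoint.
Fix an ownership of variables as in (E2) for its clauses.
Call a cell \emph{foreign} to an interval of $C$ if it lies in that interval and $C$ does not own its variable.
The $i$th interval has at most $2(2+\ell_i/(k-2))\le4+\ell_i/20$ foreign cells.Discard every cell that is foreign to some interval.
A cell lies in at most one interval of the owner of its variable.
So we lose at most $2\sum_i(4+\ell_i/20)$ incidences between cells and intervals.
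Each remaining cell lies in exactly one interval, and at least $\sum_i(k-10+0.9\ell_i)$ cells remain.

Suppose the candidate is a cluster, and consider a remaining cell in a run of $C$.
Its bit must make the literal of $C$ false.
Otherwise it is marked by a clause other than $C$, and so it lies in a second run of the same cluster.
The initial law is spread and the later bits are independent and uniform.
Hence the candidate occurs with mass at most
\[
 \prod_i(z/2)^{k-10+0.9\ell_i}\le\prod_iq(\ell_i),\qquad\text{where }q(\ell)=(2\e)^{10}2^{-k}\,0.6^{\ell}.
\]

\emph{Summing over candidates.}
We use the tree bound of \cite{KP86}.
For an interval $R$ of size $1+\ell$, put $a(R)=(1+\ell)/10$ and $g(R)=q(\ell)\e^{a(R)}$.
The number of intervals of size $1+\ell'$ adjacent to $R$ is at most
\[
 (k+\ell)D(1+\ell')+(1+\ell)D(k+\ell')\le2kD(1+\ell)(1+\ell').
\]
By the choice of $c$,
\[
 \sum_{R'\sim R}g(R')\e^{a(R')}\le(1+\ell)\,16c\,(2\e)^{10}\frac{\e^{0.2}}{(1-0.6\,\e^{0.2})^2}\le a(R).
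\]
Consider rooted trees of intervals in which the children of each node are distinct intervals adjacent to it.
Weight a tree by the product of $g$ over its non-root nodes.
By induction on the depth, the trees rooted at $R$ have total weight at most
\[
 \prod_{R'\sim R}\bigl(1+g(R')\e^{a(R')}\bigr)\le\e^{a(R)} .
\]
Every candidate has a spanning tree, and there are $O_k(ns_0)$ intervals of each size.
The candidates of size at least $s_0$ therefore have total mass at most
\[
 \e^{-s_0/10}\sum_Rg(R)\e^{a(R)}=O_k\bigl(ns_0\e^{-s_0/10}\bigr)=o_n(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coalesce}
Run two copies from arbitrary initial solutions with the same proposals, and mark each copy separately.
If all clusters of both copies have size less than $s_0$, then the copies agree after sweep $2s_0$.
\end{lemma}
\begin{proof}
We first show that the marks agree from sweep $s_0$ onwards.
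Take a cell of such a sweep that is marked in the first copy.
It lies in a cluster $\mathcal C$ of that copy, and $\mathcal C$ has no cell of sweep $0$.
We claim, by induction in time, that every marked cell of $\mathcal C$ is also marked in the second copy.
Such a cell is marked by some clause $C$, so it is a head of a run of $C$, and this run belongs to $\mathcal C$.
The most recent cells of the other variables of $C$ lie in this run.
Their bits are common to both copies, and their marks transfer by induction.
So $C$ marks the cell in the second copy too.
The converse follows by symmetry.

Now suppose that the values differ at a cell $\gamma$ of a sweep later than $s_0$.
The proposal is then rejected in exactly one copy, by some clause $C$.
So $C$ marks $\gamma$ in that copy, and hence in both copies.
Thus $\gamma$ is a head of a run of $C$ in the first copy.
Since $C$ does not reject the proposal in the other copy, the values also differ at an earlier cell $\gamma'$ of this run.
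If the sweep of $\gamma'$ is later than $s_0$, repeat the argument with $\gamma'$.
Consecutive runs found in this way are equal or adjacent.
A disagreement in sweep $2s_0$ would therefore give a cluster that reaches back to sweep $s_0$.
Its size would be at least $s_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pinned}]
Start two copies from any two solutions.
Run the first two factors of $M$ independently, and the last with common proposals.
By Lemmas~\ref{lem:density}--\ref{lem:coalesce}, the copies agree at the end with probability $1-o_n(1)$.

The kernel $M$ preserves $\mu_\xi$. Let $\Pi$ be averaging with respect to $\mu_\xi$.
Then $M-\Pi$ has norm $o_n(1)$ on $L^\infty$ and norm at most $2$ on $L^1(\mu_\xi)$.
By the Riesz--Thorin theorem, its norm on $L^2(\mu_\xi)$ is at most $1/2$.
Each $P_v$ and $\e^{t\mathcal L}$ is a contraction on $L^2(\mu_\xi)$.
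Also $\|f-\e^{t\mathcal L}f\|^2\le t\,\DF_{\mu_\xi}(f)$, because $(1-\e^{-y})^2\le y$ for $y\ge0$.
For $f$ of mean zero, telescoping gives
\begin{align*}
 \tfrac12\|f\|\le\|f-Mf\|&\le(t_1+2s_0)\sum_{v\in U}\|f-P_vf\|+\|f-\e^{t_2\mathcal L}f\|\\
 &\le\bigl((t_1+2s_0)\sqrt n+\sqrt{kn}\bigr)\sqrt{\DF_{\mu_\xi}(f)} .
\end{align*}
Thus $\Var_{\mu_\xi}f\le O_k(n\ln^2n)\,\DF_{\mu_\xi}(f)$.
\end{proof}

\section{Rapid Mixing of Glauber Dynamics}\label{sec:mixing}

It remains to compare the marginal on the buffer with the original chain.
For $f:\Omega\to\mathbb R$, let $f_\xi$ be its restriction to $\Omega_\xi$, and put
\[
 \bar f(\xi)=\E_{\mu_\xi}f_\xi,\qquad \mathcal V(f)=\sum_\xi\nu(\xi)\Var_{\mu_\xi}f_\xi .
\]

\begin{lemma}\label{lem:comparison}
For every $f$, we have $\mathcal D(\bar f)\le3n^{\eta}\bigl(n\,\mathcal V(f)+2\,\DF_\mu(f)\bigr)$.
\end{lemma}
\begin{proof}
Let valid assignments $\xi,\xi'$ differ only at $v$, and let $I=\Omega_\xi\cap\Omega_{\xi'}$.
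Lemma~\ref{lem:weight}, applied to the block of $v$ with $S=\emptyset$, gives $\wt(\{v\})\le\eta\ln n$.
By Lemma~\ref{lem:extension},
\[
 |I|\ge n^{-\eta}\max\{|\Omega_\xi|,|\Omega_{\xi'}|\}.
\]
By Jensen's inequality, the average of $f_\xi$ over $I$ differs from $\bar f(\xi)$ by at most $(n^\eta\Var_{\mu_\xi}f_\xi)^{1/2}$.
The same holds for $\xi'$.
Passing from $\bar f(\xi)$ to $\bar f(\xi')$ through these two averages, we get
\begin{multline*}
 \min\{\nu(\xi),\nu(\xi')\}\bigl(\bar f(\xi)-\bar f(\xi')\bigr)^2\\
 \le3n^\eta\Bigl[\nu(\xi)\Var_{\mu_\xi}f_\xi+\nu(\xi')\Var_{\mu_{\xi'}}f_{\xi'}+\frac1{|\Omega|}\sum_{\sigma\in I}\bigl(f_\xi(\sigma)-f_{\xi'}(\sigma)\bigr)^2\Bigr].
\end{multline*}
Sum over the pairs $\{\xi,\xi'\}$.
Each $\xi$ occurs in at most $n$ pairs, and each pair of solutions in \eqref{eq:DF} occurs at most once in the last term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
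By Lemmas~\ref{lem:expansion}--\ref{lem:hybrid}, with probability $1-o_n(1)$ the formula and all its subformulas satisfy (P1)--(P5).
Fix any one of them.
It is satisfiable by Lemmas~\ref{lem:connected} and~\ref{lem:extension}.
Averaging Proposition~\ref{prop:pinned} over $\xi\sim\nu$ gives $\mathcal V(f)\le n^{1.1}\DF_\mu(f)$.
By the law of total variance, Proposition~\ref{prop:marginal} and Lemma~\ref{lem:comparison},
\[
 \Var_\mu f=\mathcal V(f)+\Var_\nu\bar f\le\bigl(n^{1.1}+3n^{1.11}(n^{2.1}+2)\bigr)\DF_\mu(f)\le n^4\,\DF_\mu(f).
\]
The Glauber dynamics has Dirichlet form $\DF_\mu/n$, so its spectral gap is at least $n^{-5}$.
It is an average of orthogonal projections, and hence positive semidefinite.
Every solution has probability at least $2^{-n}$.
Lemma~\ref{lem:gap} now gives $\tau_{\mathrm{mix}}(\varepsilon)\le n^5(n+\ln(1/\varepsilon))$.
\end{proof}

\end{document}
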